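\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Theta correspondences and the motives of unitary modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the composition of two cohomological theta lifts between compact unitary Shimura varieties of arbitrary rank is a morphism of Andr\'e motives, up to an explicit CM twist. This realizes endoscopic transfers from $U(n)\times U(1)\times U(1)$ to $U(n+2)$ by motivated, hence absolute Hodge, cycles. It does the same for the Jacquet--Langlands transfer in every even rank, provided that two central $L$-values are non-zero.
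\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A modular form usually has more than one motive. Scholl \cite{Sc} cut one out of the Kuga--Sato varieties over a modular curve. The analogous construction over a Shimura curve is due to Iovita and Spiess \cite{IS} in even weight and to Masdeu and Seveso \cite{MS} in every weight. The Jacquet--Langlands correspondence matches the Galois representations on the two sides, and \cite{MS} points out that a lifting of this matching to motives is missing. The same problem appears whenever Langlands functoriality relates the cohomology of two Shimura varieties. The Tate conjecture predicts a cycle on their product, and as a rule no Shimura subvariety provides it.

For $H^1$ with constant coefficients, the cycle exists by Faltings' isogeny theorem. In higher degree, Ichino and Prasanna \cite{IP} proposed to look for an absolute Hodge class. For quaternionic Shimura varieties with a definite real place they constructed a Hodge class, which is Galois invariant if Kottwitz's conjecture holds. Sweeting \cite{Sw} obtained algebraic cycles in some cases, and Hodge classes in others, for the Yoshida lift to $GSp_4$. Xue \cite{Xu} studied those Tate classes on products of unitary Shimura varieties which do come from a diagonal subvariety.

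Our purpose is to realize functoriality, for unitary groups of arbitrary rank, by \emph{motivated} cycles in the sense of Andr\'e \cite{An}. Such cycles are absolute Hodge, and they are algebraic if the standard conjecture of Lefschetz type holds.

Let $V$ be an $n$-dimensional hermitian space for a CM extension $E/F$, definite at one real place at least. An irreducible representation $\pi_f$ of $U(V)(\A_f)$ and a coefficient system $R$ on the Shimura variety $X_V$ give an Andr\'e motive
\[
M(\pi_f,R)=\Hom_{U(V)(\A_f)}\bigl(\pi_f,H^\bullet(X_V,R)\bigr).
\]
Suppose that $\pi_f$ has, say, a cuspidal base change $\Pi$. Let $\mu_1,\mu_2$ be conjugate self-dual Hecke characters whose infinity types lie respectively below and above those of $\Pi$.

Assume first that $\mu_1,\mu_2$ have the parity of $\Pi$ and satisfy a mild condition at one finite place. We construct a representation $\pi'_f$ of a unitary group of rank $n+2$, with base change $\Pi\boxplus\mu_1\boxplus\mu_2$, and an embedding of motives
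\begin{equation}\label{intro1}
M(\pi_f,R)\otimes\chi\hookrightarrow M(\pi'_f,R'),
\end{equation}
where $\chi$ is a CM motive of rank one (Theorem \ref{endoscopy}).

Assume next that $n$ is even, that $\mu_1,\mu_2$ have the other parity, and that $L(\frac12,\Pi\otimes\mu_k^{-1})\neq0$ for $k=1,2$. Let $V'$ be obtained from $V$ by changing it at the finite places where the root numbers of the two twists differ. We construct a Jacquet--Langlands transfer $\pi'_f$ of $\pi_f$ to $U(V')$ and an isomorphism
\begin{equation}\label{intro2}
M(\pi_f,R)\simeq M(\pi'_f,R)
\end{equation}
(Theorem \ref{JL}). Both results come from Theorem \ref{main}, which makes no assumption on $\pi_f$: the composition of two theta lifts, from $V_1$ to $W$ and from $W$ to $V_2$, is motivated up to a CM twist.

The idea of restricting a non-tempered class from $X_{V_1\oplus V_2}$ to $X_{V_1}\times X_{V_2}$ is due to Ichino and Prasanna; compare also \cite{Ik}. Their class comes from the exceptional isogeny between $SU(2,2)$ and $SO(4,2)$, which confines it to rank two. Ours is the theta lift $\xi$ of a character of $U(W)$. The main point is that $\xi$ spans a CM motive. An identity in the Fock model shows that, after multiplication by suitable powers of the K\"ahler class, $\xi$ agrees with a sum of products of theta lifts from $U(1)$. These lifts are in turn controlled by special cycles, through the Thom lemma of Kudla and Millson \cite{KM} and a motivic version of an averaging argument of Venkataramana \cite{Ve}. The proof of Theorem \ref{main} needs neither a multiplicity formula nor any knowledge of the Galois representations.

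Let us state the limits of the results. First, we do not prove that the cycles are algebraic. Second, the non-vanishing required for \eqref{intro2} is a hypothesis that we do not remove (see \S\ref{final}), whereas \eqref{intro1} needs no such hypothesis. Finally, as in \cite{IP}, we use a definite real place. Thus the question of \cite{MS} in its original form, for Chow motives over $\Q$, is not settled here.

In \S2 we recall the motives in question, and in \S3 we show how to pass from cup products to exterior products. In \S4 we construct the theta lift in cohomology and prove that it is injective whenever the automorphic lift is non-zero. In \S5 we determine the motive spanned by $\xi$. The main theorems are deduced in \S6, and \S7 discusses their realizations.

We fix a CM extension $E/F$ with quadratic character $\eta_{E/F}$, a CM type $\Phi$, which we identify with the set of real places of $F$, and an element $\tau_0\in\Phi$. We write $\A$ for the ad\`eles of $F$. \emph{All hermitian spaces are positive definite at $\tau_0$}, hence anisotropic. We put $V_\tau=V\otimes_{E,\tau}\C$ for $\tau\in\Phi$. The signatures of $V$ and $W$ are denoted by $(p_\tau,q_\tau)$ and $(r_\tau,s_\tau)$, and $W\le V$ means that $r_\tau\le p_\tau$ and $s_\tau\le q_\tau$ for all $\tau$. Exponents and partitions are usually tuples indexed by $\Phi$. For example, $S_\lambda V=\bigotimes_\tau S_{\lambda_\tau}V_\tau$, where $S_{\lambda_\tau}$ is the Schur functor.

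\section{Motives attached to unitary groups}

Let $\cG$ be the motivic Galois group of Andr\'e's motives over $\C$, for the Betti realization \cite{An}. It is a pro-reductive group over $\Q$, and $\cG_\C$ contains the Hodge cocharacter. By a \emph{motive} we mean a finite dimensional representation of $\cG_\C$. Given a character $\chi$ of $\cG_\C$, a \emph{$\chi$-class} is a vector, possibly zero, on which $\cG_\C$ acts by $\chi$. Let $\bt$ be the character of $H^2(\mathbf P^1)$.

On smooth projective varieties, pull-backs, cup products and the K\"unneth isomorphism are equivariant. A Gysin map of codimension $k$ takes $\chi$-classes to $\chi\bt^k$-classes. The $\bt^k$-classes in $H^{2k}$ are the complex linear combinations of motivated classes; in particular algebraic classes are $\bt^k$-classes. A character is \emph{CM} if it belongs to the group generated by the characters that occur in the $H^1$ of CM abelian varieties.

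Let $G_V=U(V)$. Its symmetric space $D_V$ consists of the orthogonal decompositions $V_\tau=V_\tau^+\oplus V_\tau^-$ into a positive and a negative subspace, for all $\tau$. We give it the complex structure for which the $V_\tau^-$ vary holomorphically. Its dimension is $d_V=\sum p_\tau q_\tau$. We choose a base point defined by an orthogonal basis of $V$, call $K_V$ its stabilizer, and write $\fg_V=\bigoplus_\tau\mathfrak{gl}(V_\tau)=\fk_V\oplus\fp_V$. The quotients of $G_V(F)\backslash D_V\times G_V(\A_f)$ by neat compact open subgroups form a tower $X_V$ of smooth projective varieties. Its cohomology is the direct limit over the levels.

Over a connected component $\Gamma\backslash D_V$, a $\Gamma$-stable lattice in $V$ defines a polarized abelian scheme $A$. Its complex structure is $\pm i$ on $V_\tau^\pm$, and $E$ acts on it up to isogeny. Every irreducible algebraic representation $R$ of $\prod GL(V_\tau)$ is a summand of a tensor product of copies of the $V_\tau$ and their duals. Equivariant maps between such products are generated by permutations, evaluations and coevaluations, so they are induced by correspondences between powers of $A$ (compare \cite{Anc}). Multiplication by $2$ splits the Leray filtration of these powers. In this way $H^d(X_V,R)$ is a motive at each level, functorially in $R$. This structure is compatible with $G_V(\A_f)$, with cup products, with Gysin maps, and with restriction along $X_{V_1}\times X_{V_2}\to X_{V_1\oplus V_2}$. In particular $M(\pi_f,R)$ is a motive.

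If $V=\langle t\rangle$ is a line, then $A$ is a CM abelian variety whose type depends only on the signs of $t$. Let $\kappa_{t,\tau}$ be the character of the line $V_\tau\subset H_1(A,\C)$. For general $V$, let $\delta_{V,\tau}$ be the character of the line $H^0(\Gamma\backslash D_V,\det V_\tau)$. If $V=\bigoplus_l\langle t_l\rangle$, restriction to the corresponding point of $D_V$ gives
\begin{equation}\label{delta}
\delta_{V,\tau}=\prod\nolimits_l\kappa_{t_l,\tau}.
\end{equation}
Hence $\delta_{V,\tau}$ is CM and, by weak approximation, depends only on the signatures of $V$. An automorphic character $\nu$ of $U(1)$ with $\nu_\tau(z)=z^{c_\tau}$ will be said to have \emph{type} $c$. We view it as a character of $G_V(\A)$ through the determinant. It defines a class in $H^0(X_V,\det^{-c})$, and multiplication by this class gives
\begin{equation}\label{twist}
M(\pi_f,R)\otimes\delta_V^{-c}\simeq M(\pi_f\nu,R\otimes\det\nolimits^{-c}).
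\end{equation}

Let $\cA_V$ be the space of automorphic forms on $G_V$, and let $R$ be irreducible. By \cite[Chapters II and VII]{BW},
\begin{equation}\label{matsushima}
M(\pi_f,R)=\bigoplus\nolimits_{\pi_\infty}\Hom(\pi_\infty\otimes\pi_f,\cA_V)\otimes H^\bullet(\fg_V,K_V;\pi_\infty\otimes R).
\end{equation}
For unitary $\pi_\infty$, the last factor is the whole space of cochains $(\wedge^\bullet\fp_V^*\otimes\pi_\infty\otimes R)^{K_V}$ if the Casimir operator has the same eigenvalue on $\pi_\infty$ and $R$, and it is zero otherwise. Two consequences will be used. Every $K_V$-equivariant endomorphism of $\wedge^\bullet\fp_V^*$ acts on harmonic forms, hence on cohomology. Moreover, if a closed form takes values in $N\otimes R$ for a $K_V$-submodule $N\subset\wedge^\bullet\fp_V^*$, then so does its harmonic projection.

We write $\ell$ for the invariant K\"ahler form that represents the canonical class. Hard Lefschetz holds for $\ell$ on $H^\bullet(X_V,R)$, because it holds on $\wedge^\bullet\fp_V^*$.

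\section{Lefschetz operators and exterior products}

In this section we drop the subscript $V$ and put $d=\dim X$.

\begin{proposition}\label{lefschetz}
Let $N\subset\wedge^k(\fp\oplus\fp)^*$ be an irreducible $K\times K$-submodule of multiplicity one. Assume that it contains an element $e=e_1\wedge\dots\wedge e_k$, where each $e_l$ has type $(1,0)$ or $(0,1)$, such that the $2k$ covectors $e_l,\bar e_l$ remain linearly independent on the diagonal copy of $\fp$.

Let $R$ be irreducible, and let $\alpha\in H^\bullet(X,R)$ and $\gamma\in H^\bullet(X,\C)$ be such that the harmonic form representing $\alpha\boxtimes\gamma$ takes values in $N\otimes R$. If $g\alpha\cup g'\gamma$ is a $\chi$-class for all $g,g'\in G(\A_f)$, then $\alpha\boxtimes\gamma$ is a $\chi$-class.
\end{proposition}

\begin{proof}
Let $[\Delta]$ be the class of the diagonal at some level. The $G(\A_f)^2$-module $H^{2d}(X\times X,\C)$ is semisimple. Its invariants are the invariant forms, since $G(F)$ is dense in $G(F_\infty)$. Let $\eta$ be the projection of $[\Delta]$ to the invariants. It is a real invariant form of type $(d,d)$ and, by semisimplicity, a finite linear combination of translates of $[\Delta]$. This observation is from \cite{Ve}. Let $T$ be multiplication by $\eta$.

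At a deep enough level, a translate of $[\Delta]$ is a combination of classes of graphs of Hecke translations. The product of $\alpha\boxtimes\gamma$ with such a class is the Gysin image of a class $g\alpha\cup g'\gamma$. Therefore $T(\alpha\boxtimes\gamma)$ is a $\chi\bt^d$-class.

Let $L$ be multiplication by the K\"ahler form $\ell$ of $X\times X$. Let $\Lambda$ and $T^*$ be the adjoints of $L$ and $T$ on $\wedge^\bullet(\fp\oplus\fp)^*$. For a covector $x$, the commutator $[\Lambda,x\wedge]$ is contraction with the symplectic dual of $x$, and it commutes with $\Lambda$. The symplectic and metric duals differ by the complex structure, which fixes $\eta$. The Leibniz rule now gives
\[
\operatorname{ad}(\Lambda)^{2d}\,T=\pm(2d)!\,T^*.
\]
On cohomology, conjugation by $\cG_\C$ multiplies $L$ by $\bt$ and $T$ by $\bt^d$. It multiplies $\Lambda$ by $\bt^{-1}$, because $\Lambda$ is determined by $L$ and the grading. Hence it multiplies $T^*$ by $\bt^{-d}$, and $T^*T(\alpha\boxtimes\gamma)$ is a $\chi$-class.

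By multiplicity one, $T^*T$ is a scalar on $N$. It remains to show that $T$ does not kill $N$. Let $\zeta$ be the average of $e\wedge\bar e$ over $K\times K$. Up to a non-zero constant, $e\wedge\bar e$ is strongly positive, and it is non-zero on the diagonal. Therefore
\[
\int_{X\times X}\eta\wedge\zeta\wedge\ell^{d-k}=\int_\Delta\zeta\wedge\ell^{d-k}\neq0 .
\]
So $\eta\wedge\zeta\ne0$, and $T$ does not kill all the translates of $e$.
\end{proof}

\section{Theta forms}

Fix a Hecke character $\mu$ of $E$ with $\mu|_{\A^\times}=\eta_{E/F}$ and $\mu_\tau(z)=z/|z|$ for $\tau\in\Phi$. Together with an additive character and an element of $E^\times$ of trace zero, it attaches to each hermitian space $\V$ a Weil representation $\omega=\omega_\infty\otimes\omega_f$ of $U(\V)(\A)$ and a theta functional $\theta$. Both are multiplicative for orthogonal sums. We take $\V=V\otimes_EW$. Then $\omega$ restricts to the Weil representation of the dual pair $G_V\times G_W$, with splitting characters $\mu^{\dim W}$ and $\mu^{\dim V}$ (see \cite{HKS}; we normalize them as in \cite{GI}).

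The base points give a decomposition $\bigoplus_\tau\V_\tau=\V^+\oplus\V^-$ into positive and negative parts. Put
\[
Q=\dim\V^-=\sum\nolimits_\tau(p_\tau s_\tau+q_\tau r_\tau),
\]
and let $z=(z_j)$ and $w=(w_1,\dots,w_Q)$ be coordinates on $\V^+$ and $\V^-$. We choose the signs of the trace zero element so that the Fock model of $\omega_\infty$ is
\[
\cP=\C[z,w^{\pm1}]\big/\langle\text{monomials in which some $w_k$ has exponent}\geq0\rangle ,
\]
where $\bigoplus_\tau\mathfrak{gl}(\V_\tau)$ acts by the same vector fields as on polynomials. The usual description is recovered by writing $y_k=\partial/\partial w_k$ and $\cP=\C[z,y]\cdot(w_1\cdots w_Q)^{-1}$. We put
\[
\cH=\C[z]\cdot(w_1\cdots w_Q)^{-1}.
\]

Let $\sigma$ be an irreducible representation of $G_W$, local or adelic. By Howe duality \cite{Ho,Mi,GT}, the coinvariants of $\omega\otimes\sigma$ are zero or have a unique irreducible quotient $\vartheta(\sigma)$, and in the latter case $\vartheta(\sigma)$ determines $\sigma$. In the former case we put $\vartheta(\sigma)=0$. In the notation of \cite{GI}, $\vartheta(\sigma)=\theta(\sigma^\vee)$.

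\subsection{Preliminary lemmas}

For $z\in\V^+$ consider the covectors $\varepsilon_k(z):Y\mapsto w_k(Yz)$ on $\fp_V\oplus\fp_W$, and put $\varepsilon(z)=\varepsilon_1(z)\wedge\dots\wedge\varepsilon_Q(z)$. Let $R$ be an algebraic representation of $G_V\times G_W$ and let $f:\V^+\oplus\V^-\to R$ be an equivariant polynomial map. We define
\[
\varphi_f=\frac{f(z)\,\varepsilon(z)}{w_1\cdots w_Q}\in\wedge^Q(\fp_V\oplus\fp_W)^*\otimes\cH\otimes R .
\]
When $W$ is definite, cocycles of this kind are classical; see \cite[Chapter VIII]{BW}, \cite{BMM} and, for coefficients, \cite{FM}.

\begin{lemma}\label{cocycle}
$\varphi_f$ is a $(\fg_V\oplus\fg_W,K_V\times K_W)$-cocycle with values in $\cP\otimes R$.
\end{lemma}

\begin{proof}
Multiplication by $f$ is a morphism of modules $\cP\to\cP\otimes R$, and it acts on $\cH$ through $f(z)$. So we may take $f=1$. The numerator and the denominator transform by the same determinant, which gives invariance under $K_V\times K_W$. An element $Y\in\fp_V\oplus\fp_W$ acts by
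\[
-\sum\nolimits_kw_k(Yz)\,\partial_{w_k}-\sum\nolimits_jz_j(Yw)\,\partial_{z_j}.
\]
The second sum kills $\cH$. The first contributes $-\sum_k\varepsilon_k\wedge\partial_{w_k}\varphi_1$ to the differential, and $\varepsilon_k\wedge\varepsilon=0$.
\end{proof}

Assume now that $W\le V$. View $\V^+$ as the space of families of maps $W_\tau^*\to V_\tau$ that respect the decompositions, and choose an isometric embedding $z_0\in\V^+$. Let $V_\tau'$ be its image and $V_\tau''$ the orthogonal complement. Decomposing matrices into blocks gives
\[
\fp_V=\fp'\oplus\fp''\oplus\fn\oplus\fn',
\]
where $\fp'$ and $\fp''$ act on $V'$ and $V''$, while $\fn$ maps $V'$ to $V''$ and $\fn'$ maps $V''$ to $V'$. Put $b=\frac12\dim\fp''$. Then
\begin{equation}\label{degree}
\dim\fn=Q-2d_W=d_V-d_W-b.
\end{equation}
The map $Y\mapsto Yz_0$ kills $\fp''\oplus\fn'$ and identifies $\fp'\oplus\fn$ with $\V^-$. It maps $\fp_W$ isomorphically onto the image of $\fp'$. Hence
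\begin{equation}\label{shape}
\varepsilon(z_0)=e\wedge(x_1+x'_1)\wedge\dots\wedge(x_{2d_W}+x'_{2d_W}),
\end{equation}
where $e$ spans the top exterior power of $\fn^*$, and $(x_l)$ and $(x'_l)$ are bases of $\fp_W^*$ and $\fp'^*$.

Expand $\varepsilon=\varepsilon^0+\dots+\varepsilon^{\rm top}\wedge\mathrm{vol}_W$ according to the degree in $\fp_W^*$, where $\mathrm{vol}_W$ is the invariant volume form.

\begin{lemma}\label{identity}
If $W\le V$, there is a constant $C\neq0$ such that $\ell^{b+d_W}\wedge\varepsilon^{\rm top}(z)=C\,\ell^b\wedge\varepsilon^0(z)$ for all $z\in\V^+$. Here $\ell$ is the K\"ahler form of $D_V$.
\end{lemma}

\begin{proof}
We have $\ell=\ell'+\ell''+\ell'''$, where $\ell'$ and $\ell''$ are non-degenerate forms on $\fp'$ and $\fp''$, and $\ell'''\in\fn^*\wedge\fn'^*$. Note that $e\wedge\ell'''=0$. By \eqref{shape}, both $\ell^{b+d_W}\wedge\varepsilon^{\rm top}(z_0)$ and $\ell^b\wedge\varepsilon^0(z_0)$ are non-zero multiples of $e\wedge(\ell')^{d_W}\wedge(\ell'')^b$. This defines $C$. The two sides are polynomial in $z$, and they transform in the same way under the complexification of $K_V$. The orbit of $z_0$ under this group consists of all the injective $z$, so it is dense.
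\end{proof}

The first part of the next lemma is a case of Howe's theory of joint harmonics \cite{Ho}. A subscript $\kappa$ denotes an isotypic component.

\begin{lemma}\label{harmonics}
\begin{enumerate}
\item If $\kappa$ is a $K_W$-type occurring in $\cH$, then $\cP_\kappa=U(\fg_V)\cH_\kappa$. The same holds with $V$ and $W$ exchanged.
\item If $W\le V$, then $U(\fg_W)\otimes_{U(\fk_W)}\cH$ maps isomorphically onto a direct summand of the $(\fg_W,K_W)$-module $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may ignore the factor $(w_1\cdots w_Q)^{-1}$. Under $\prod GL(W_\tau^\pm)$, the variables $y$ span copies of the standard representations and the variables $z$ span copies of their duals. The type $\kappa$ occurs in a tensor product of these duals. By the first fundamental theorem of invariant theory, the equivariant maps from this tensor product to $\C[z,y]$ are spanned by those which send each factor to a variable $z$ and contract the remaining variables in pairs. So $\cP_\kappa$ is generated from $\cH_\kappa$ by multiplication by the $K_W$-invariant bilinear forms in $(z,y)$. Each of these multiplications differs from an operator in $\fp_V$ by one that lowers the degree and commutes with $K_W$. Induction on the degree concludes.

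(2) The leading terms of a basis of $\fp_W$ are bilinear forms in $(z,y)$. At $z=z_0$ they are independent linear forms in $y$, because $Y\mapsto Yz_0$ is injective on $\fp_W$. Hence they are algebraically independent over $\C[z]$, and injectivity follows from Poincar\'e--Birkhoff--Witt. By (1), the image is a sum of $K_V$-isotypic components of $\cP$. The other components form a complement.
\end{proof}

\subsection{Theta lifts in cohomology}

We keep the assumption $W\le V$. Let $\lambda$ be a tuple of partitions with at most $\dim W$ parts. Define
\[
f_\lambda(v)=S_\lambda(v)\in\Hom(S_\lambda W^*,S_\lambda V)=S_\lambda V\otimes S_\lambda W .
\]
Let $\sigma$ be an irreducible $(\fg_W,K_W)$-module and let $x\in(\wedge^d\fp_W^*\otimes\sigma\otimes S_\lambda W^*)^{K_W}$. Contracting the coefficients in $\varphi_{f_\lambda}\wedge x$ and taking the coefficient of $\mathrm{vol}_W$ gives
\[
\widetilde\Psi(x)\in\wedge^{d+Q-2d_W}\fp_V^*\otimes(\cH\otimes\sigma)^{K_W}\otimes S_\lambda V .
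\]
Let $\Psi(x)$ be its image under the quotient map $\mathrm{pr}:\cP\otimes\sigma\to\vartheta(\sigma)$. The following result is a version, at the level of cochains, of Li's theorem that theta lifts of sufficiently regular discrete series are cohomological \cite{Li}.

\begin{proposition}\label{local}
Suppose that $H^\bullet(\fg_W,K_W;\sigma\otimes S_\lambda W^*)\ne0$. Then $\vartheta(\sigma)\neq0$, the map $\Psi$ is injective, and the Casimir operator has the same eigenvalue on $\vartheta(\sigma)$ and on $S_\lambda V$.
\end{proposition}

\begin{proof}
View $\widetilde\Psi(x)$ as a polynomial in $z$, and write $x=\sum_Ix_I\otimes u_I$ in the basis of \eqref{shape}. The value of $\widetilde\Psi(x)$ at $z_0$ is a non-zero multiple of $\sum_I\pm e\wedge x'_I\otimes S_\lambda(z_0)u_I$. Since $S_\lambda(z_0)$ is injective, so is $\widetilde\Psi$. In particular $(\cH\otimes\sigma)^{K_W}\ne0$, so there is a non-zero $K_W$-map $\cH\to\sigma^\vee$. It extends to $\cP$ by Lemma \ref{harmonics}(2). Hence $\vartheta(\sigma)\neq0$.

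We claim that $\mathrm{pr}$ is injective on $(\cH\otimes\sigma)^{K_W}$. Cauchy's formula gives $\cH=\bigoplus_\kappa\kappa'\otimes\kappa$, where $\kappa\mapsto\kappa'$ is a bijection between the $K_W$-types and the $K_V$-types that occur. Thus
\[
(\cH\otimes\sigma)^{K_W}=\bigoplus\nolimits_\kappa\kappa'\otimes\Hom_{K_W}(\kappa^*,\sigma).
\]
The kernel is $K_V$-stable. If it were non-zero, it would contain $\kappa'\otimes\iota$ for some $\iota\ne0$. By $K_W$-invariance, $\mathrm{pr}$ would kill $\cH_\kappa\otimes\iota(\kappa^*)$. By Lemma \ref{harmonics}(1) it would kill $\cP_\kappa\otimes\iota(\kappa^*)$, and hence $\cP\otimes\iota(\kappa^*)$. But the vectors $u\in\sigma$ with $\mathrm{pr}(\cP\otimes u)=0$ form a proper submodule of the irreducible module $\sigma$. This contradiction proves the claim, so $\Psi$ is injective.

Finally, the Casimir operator $\Omega$ of $\mathfrak{gl}_n$ acts on $S_\beta(\C^n)$ and on its dual by $\sum_l\beta_l(\beta_l+n+1-2l)$. So on $\C[\V_\tau]=\bigoplus_\beta S_\beta V_\tau^*\otimes S_\beta W_\tau^*$ the difference $\Omega_{V_\tau}-\Omega_{W_\tau}$ is $\dim V-\dim W$ times the Euler operator. This is an identity of differential operators, so it also holds on $\cP$. The Euler operator comes from the centre of $\mathfrak{gl}(W_\tau)$. By Wigner's lemma, $\sigma^\vee$ has the infinitesimal character of $S_\lambda W^*$, and the last assertion follows.
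\end{proof}

For $\phi\in\omega_f$, Lemma \ref{cocycle} shows that
\[
\Theta(f,\phi)(g,h)=\theta\bigl(\omega(g,h)(\varphi_f\otimes\phi)\bigr)
\]
is a closed $R$-valued $Q$-form on $X_V\times X_W$. This holds for any $V$ and $W$. A change of base points transports $\varphi_f$ by an element of the real group, so it changes this form only by a scalar. Moreover, $\varepsilon$ is multiplicative up to sign for orthogonal sums in $V$ or in $W$. Hence a theta form attached to a product of polynomials and to a pure tensor $\phi$ restricts to the product of the theta forms of the summands.

For $W\le V$ we define
\[
\Theta_\phi:H^d(X_W,S_\lambda W^*)\to H^{d+Q-2d_W}(X_V,S_\lambda V),\qquad x\mapsto\int_{X_W}\Theta(f_\lambda,\phi)\wedge x,
\]
where the integral is normalized by a fixed Haar measure. Let $u\in M(\sigma_f,S_\lambda W^*)$. The map $\phi\otimes y\mapsto\Theta_\phi(u(y))$ on $\omega_f\otimes\sigma_f$ is $G_W(\A_f)$-invariant and $G_V(\A_f)$-equivariant. Its target is semisimple, so it factors through $\vartheta(\sigma_f)$. We obtain a linear map
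\[
\Theta_{W,V}:M(\sigma_f,S_\lambda W^*)\to M(\vartheta(\sigma_f),S_\lambda V).
\]

\begin{proposition}\label{injective}
Assume that every irreducible subrepresentation of $\cA_W$ that contributes to $M(\sigma_f,S_\lambda W^*)$ has a non-zero global theta lift to $G_V$. Then $\Theta_{W,V}$ is injective.
\end{proposition}

\begin{proof}
Let $\sigma=\sigma_\infty\otimes\sigma_f$ contribute. Since $\cA_V$ is semisimple, integration against theta functions gives a linear map $\Hom(\sigma,\cA_W)\to\Hom(\vartheta(\sigma),\cA_V)$. It is injective by hypothesis. In terms of \eqref{matsushima}, $\Theta_{W,V}$ is the sum over $\sigma_\infty$ of the tensor products of these maps with $\Psi$. By Proposition \ref{local}, $\Psi$ is injective and its values are harmonic cochains. Distinct $\sigma_\infty$ have distinct lifts, so the sum is injective.
\end{proof}

\section{Theta classes attached to characters}

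\subsection{Lines}

Let $W=\langle t\rangle$ be a line. We identify $\V$ with $V$ as a vector space and evaluate theta forms at the identity of $G_W$.

\begin{proposition}\label{lines}
There are CM characters $\rho_\tau$, for $\tau\ne\tau_0$, with the following property. For any hermitian spaces $V$ and $W$ put
\[
\rho(V,W)=\prod\nolimits_{\tau\neq\tau_0}\rho_\tau^{\,q_\tau r_\tau}\,(\bt\rho_\tau^{-1})^{p_\tau s_\tau}.
\]
Then, for $W=\langle t\rangle$, for every $V$, every $a\in\mathbb N^\Phi$ and every $\phi$, the class $\alpha\in H^Q(X_V,\Sym^aV)$ of $\Theta(v\mapsto v^a,\phi)$ is a $\rho(V,W)\kappa_t^a$-class.
\end{proposition}

\begin{proof}
\emph{Step 1: enlarging $V$.} Let $V_0$ be such that $V_0\otimes W$ is totally positive. Adding $V_0$ to $V$ does not change $Q$ or $\rho(V,W)$. For every non-zero $u\in\cP$ there is $\phi_0$ with $\theta(u\otimes\phi_0)\neq0$. Indeed, in a Schr\"odinger model one takes the characteristic function of a small neighbourhood of a rational point at which $u$ is non-zero. Applying this to $V_0$, we see that $\alpha$ is obtained from a class of the same kind for $V\oplus V_0$, by restriction to $X_V$ and projection to $\Sym^aV$. So we may assume that $V$ is \emph{large}, by which we mean that $\dim\V_\tau^+>Q+1$ for all $\tau$.

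We use the letter $\beta$ for the classes with $a=0$. For large $V$ some $\beta$ is non-zero. Indeed, the theta form is non-zero for suitable $\phi$, it is closed, and it has type $(0,Q)$ for the complex structure of the compact K\"ahler manifold $X_\V$.

\emph{Step 2: every product $\alpha\cup\bar\beta$ is a $\bt^Q\kappa_t^a$-class.} This is the argument of \cite{KM}. Let $\varrho$ be the representation of the Heisenberg group underlying $\omega$. Poisson summation gives
\[
\theta(u)\overline{\theta(u')}=\sum\nolimits_{x\in V}\langle\varrho(x)u,u'\rangle ,
\]
and the map from $u\otimes\bar u'$ to the function $x\mapsto\langle\varrho(x)u,u'\rangle$ is equivariant for the linear action of $G_V$. On a component $\Gamma\backslash D_V$, the class $\alpha\cup\bar\beta$ is therefore represented by a uniformly convergent sum $\sum_{x\in V}c(x)\varphi_x$. Here $c$ is $\Gamma$-invariant, and the $\varphi_x$ are closed $\Sym^aV$-valued $2Q$-forms on $D_V$ with $g^*\varphi_{gx}=g\varphi_x$ for $g\in G_V(F_\infty)$. The components of $\varphi_x$ at $gK_V$ are polynomials in $g^{-1}x$ times a Gaussian. It suffices to treat the sum over one $\Gamma$-orbit.

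The form $\varphi_0$ is invariant. Its class comes from $H^{2Q}(\fg_V,K_V;\Sym^aV)$, so it vanishes if $a\ne0$. If $a=0$, it is a polynomial in the Chern classes of the bundles $V_\tau^\pm$, hence a $\bt^Q$-class.

Let $x\neq0$, so that $(x,x)\ne0$. Let $G_x$ and $\Gamma_x$ be its stabilizers, and let $D_x\subset D_V$ be the symmetric space of $x^\perp$. The nearest point projection $\mathrm p$ makes $\Gamma_x\backslash D_V$ a vector bundle over the compact manifold $\Gamma_x\backslash D_x$. At distance $r$ from the zero section, $\varphi_x$ is $O(\exp(-c_1e^{c_2r}))$ with $c_1,c_2>0$. Let $\gamma$ be a closed form on $\Gamma\backslash D_V$ with values in the dual local system. The radial homotopy gives a primitive of $\gamma-\mathrm p^*(\gamma|_{D_x})$ that grows at most exponentially in $r$, as does the volume. By unfolding and Stokes' theorem, the pairing of the orbit sum with $\gamma$ is
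\[
\int_{\Gamma_x\backslash D_V}\varphi_x\wedge\gamma=\int_{\Gamma_x\backslash D_x}\mathrm p_*\varphi_x\wedge\gamma .
\]
Thus the class of the orbit sum is the Gysin image of $\mathrm p_*\varphi_x$.

If $t(x,x)$ is negative at some $\tau$, the complex codimension of $D_x$ is at least $\dim\V_\tau^+>Q$, so $\mathrm p_*\varphi_x=0$. Otherwise the codimension is $Q$, and $\mathrm p_*\varphi_x$ is a constant vector fixed by $G_x(F_\infty)$, that is, a multiple of $x^a$. Over $\Gamma_x\backslash D_x$ the line $Ex$ defines a constant abelian subscheme, and $(x,x)$ has the signs of $t$. So $x^a$ is a $\kappa_t^a$-class, and its Gysin image is a $\bt^Q\kappa_t^a$-class.

\emph{Step 3: the classes $\alpha$ are eigenvectors.} Put $Q_\tau=\dim\V_\tau^-$, and let $N_1\subset\wedge^Q\fp_V^*$ be the span of the $\varepsilon(z)$. Up to a character it is $\bigotimes_\tau\Sym^{Q_\tau}\V_\tau^+$, so $N=N_1\boxtimes\bar N_1$ is irreducible. The action of the centre of $K_V\times K_V$ forces any copy of $N$ in degree $2Q$ to have, at each $\tau$ and in each factor, degree $Q_\tau$ and the same pure type as $N$. Exterior powers of $\Hom(\V_\tau^+,\V_\tau^-)$ are multiplicity free, so $N$ has multiplicity one. If $z_\tau$ and $z'_\tau$ are linearly independent for all $\tau$, the element $\varepsilon(z)\boxtimes\overline{\varepsilon(z')}$ satisfies the condition of Proposition \ref{lefschetz}.

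Translates of theta classes are theta classes. Step 2 and Proposition \ref{lefschetz} show that every $\alpha\boxtimes\bar\beta$ is a $\bt^Q\kappa_t^a$-class. Fix $\beta\ne0$. A non-zero pure tensor is an eigenvector only if both factors are. So there is a character $\rho_t(V)$, independent of $a$ and $\phi$, such that every $\alpha$ is a $\rho_t(V)\kappa_t^a$-class.

\emph{Step 4: computation of $\rho_t(V)$.} By Step 1, $\rho_t(V)$ does not change when a totally positive space is added to $\V$. If $V_1$ and $V_2$ are large, a suitable class $\beta$ for $V_1\oplus V_2$ restricts to $\beta_1\boxtimes\beta_2\neq0$, so $\rho_t$ is multiplicative. It is trivial if $Q=0$.

For $\tau\ne\tau_0$, fix a space $U_\tau$ of signature $(3,1)$ at $\tau$ and $(4,0)$ elsewhere, and a non-zero class $\beta_\tau\in H^1(X_{U_\tau},\C)$ attached to $\V=U_\tau$. By Landherr's classification, $\V$ and $\bigoplus U_\tau^{Q_\tau}$ become isometric after adding totally positive spaces. If $V\otimes W=U_\tau$, then $X_V$ is $X_{U_\tau}$ when $\tau(t)>0$, and it is the complex conjugate variety $\overline{X}_{U_\tau}$ when $\tau(t)<0$. Let $\rho_\tau$ and $\rho'_\tau$ be the characters of $\beta_\tau$ on these two varieties. We have shown that
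\[
\rho_t(V)=\prod\nolimits_{\tau(t)>0}\rho_\tau^{\,q_\tau}\prod\nolimits_{\tau(t)<0}(\rho'_\tau)^{p_\tau}.
\]

Since $\cG$ is defined over $\Q$, all the $\mathrm{Aut}(\C)$-conjugates of $\beta_\tau$ are eigenvectors. They span a rational sub-Hodge structure of $H^1$ on which $\cG$ acts through a commutative group, so $\rho_\tau$ is CM. Each conjugate has type $(1,0)$ or $(0,1)$ on $X_{U_\tau}$, and the opposite type on $\overline X_{U_\tau}$. Hence the conjugates of $\beta_\tau\boxtimes\beta_\tau$ span a rational subspace of $H^{1,1}(X_{U_\tau}\times\overline X_{U_\tau})$. By the Lefschetz theorem on $(1,1)$-classes, $\rho_\tau\rho_\tau'=\bt$.
\end{proof}

\subsection{Spaces of arbitrary dimension}

Let $W\le V$ and $m=\dim W$. Let $c\in\mathbb N^\Phi$, let $\nu$ be a character of type $c$, and write $[c]$ for the tuple of partitions $(c_\tau,\dots,c_\tau)$ with $m$ parts. Since $S_{[c]}W=\det^c$, the product $\Xi=\Theta(f_{[c]},\phi)\,\nu$ is a closed form on $X_V\times X_W$ with values in $S_{[c]}V$.

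\begin{theorem}\label{characters}
The class $\xi=\int_{X_W}\Xi\in H^{Q-2d_W}(X_V,S_{[c]}V)$ is a $\rho(V,W)\,\delta_W^c\,\bt^{-d_W}$-class.
\end{theorem}

\begin{proof}
Consider also $\xi'=\int_{X_W}\Xi\wedge\mathrm{vol}_W\in H^Q(X_V,S_{[c]}V)$. The class of the restriction of $\Xi$ to $X_V\times\{y\}$ is locally constant in $y$. So $\xi'$ is a finite linear combination of these classes, with $y=(y_0,h)$, where $y_0$ is the base point of $D_W$ and $h\in G_W(\A_f)$.

The point $y_0$ comes from a decomposition $W=\bigoplus_l\langle t_l\rangle$. The polynomial $f_{[c]}$ is homogeneous of degree $c$ in each of the $m$ corresponding vectors of $V$. It therefore factors through a $G_V$-equivariant linear map $(\Sym^cV)^{\otimes m}\to S_{[c]}V$. Write $\omega(h)\phi$ as a sum of pure tensors. Then the restriction of $\Xi$ is the image under this map of a sum of products $\alpha_1\cup\dots\cup\alpha_m$, where $\alpha_l$ is attached to the line $\langle t_l\rangle$. By Proposition \ref{lines} and \eqref{delta}, $\xi'$ is a $\rho(V,W)\delta_W^c$-class.

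The forms defining $\xi$ and $\xi'$ are given by the same theta integral, applied to $\varepsilon^{\rm top}$ and to $\varepsilon^0$. Lemma \ref{identity} gives
\[
\ell^{b+d_W}\cup\xi=C\,\ell^b\cup\xi'.
\]
By \eqref{degree}, the degree of $\xi$ is $d_V-(b+d_W)$. Hard Lefschetz says that multiplication by $\ell^{b+d_W}$ is injective in this degree, and the theorem follows.
\end{proof}

\section{The functoriality of the motives}

Let $V_1\le W\le V_2$ and $m=\dim W$. Let $\lambda$ be a tuple of partitions with at most $\dim V_1$ parts, extended by zeros to length $m$. Let $\nu$ be a character of type $c$, where $c_\tau\geq\lambda_{\tau,1}$ for all $\tau$. Put $\lambda'_\tau=(c_\tau-\lambda_{\tau,m},\dots,c_\tau-\lambda_{\tau,1})$, so that $S_\lambda W\otimes\det^{-c}\simeq S_{\lambda'}W^*$.

\begin{theorem}\label{main}
Let $\pi_f$ be any irreducible representation of $G_{V_1}(\A_f)$. The composition $\Theta_{W,V_2}\circ\nu\circ\Theta_{V_1,W}$ is a morphism of motives
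\[
M(\pi_f,S_\lambda V_1^*)\otimes\chi\to M\bigl(\vartheta(\vartheta(\pi_f)\nu),S_{\lambda'}V_2\bigr),\qquad\chi=\rho(V_1\oplus V_2,W)\,\delta_W^c\,\bt^{-d_W-d_{V_1}}.
\]
If the three spaces have the same signatures, then $\chi=\delta_{V_2}^c$.
\end{theorem}

\begin{proof}
It suffices to treat the map $x\mapsto\Theta_{\phi_2}(\nu\,\Theta_{\phi_1}(x))$ for fixed $\phi_1,\phi_2$. By Fubini's theorem it equals $x\mapsto\pm\int_{X_{V_1}}\zeta\cup x$, where
\[
\zeta=\int_{X_W}\Theta(f_\lambda,\phi_1)\wedge\Theta(f_{\lambda'},\phi_2)\,\nu\in H^\bullet(X_{V_1}\times X_{V_2},S_\lambda V_1\otimes S_{\lambda'}V_2).
\]
Here we use the pairing $S_\lambda W\otimes S_{\lambda'}W\to\det^c$.

Put $V=V_1\oplus V_2$. The coordinates of $\langle f_\lambda(v_1),f_{\lambda'}(v_2)\rangle$ are polynomials on $V\otimes W$ that transform by $\det^c$ under $G_W$. By Cauchy's formula, the coordinates of $f_{[c]}$ form a basis of these polynomials. So there is a unique linear map $u:S_{[c]}V\to S_\lambda V_1\otimes S_{\lambda'}V_2$ with $\langle f_\lambda,f_{\lambda'}\rangle=u\circ f_{[c]}$. By uniqueness, $u$ is equivariant for $G_{V_1}\times G_{V_2}$. Multiplicativity of theta forms gives
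\[
\zeta=\pm u\bigl(\xi|_{X_{V_1}\times X_{V_2}}\bigr),
\]
where $\xi$ is the class of Theorem \ref{characters} for $\phi=\phi_1\otimes\phi_2$. Therefore $\zeta$ is a $\chi\bt^{d_{V_1}}$-class. Integration over $X_{V_1}$ contributes the factor $\bt^{-d_{V_1}}$, and the first assertion follows.

If the signatures agree, then $V$ has signatures $(2r_\tau,2s_\tau)$. So $\rho(V,W)=\bt^{2d_W}$, while $\delta_W=\delta_{V_2}$.
\end{proof}

\subsection{Application to endoscopic and Jacquet--Langlands transfers}

\begin{definition}
Let $\dim V=n$, let $R$ be irreducible, and suppose that $M(\pi_f,R)\neq0$. Let $a_{\tau,1}>\dots>a_{\tau,n}$ be the infinitesimal character of $R^*$ at $\tau$. We say that $\pi_f$ has \emph{base change} $\Pi$ if $\Pi$ is an isobaric sum of unitary cuspidal representations of general linear groups over $E$, whose parameter is that of $\pi_v$ at each finite place $v$ and is $\bigoplus_l(z/\bar z)^{a_{\tau,l}}$ at $\tau$.

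Two Hecke characters with $\mu_{k,\tau}(z)=(z/\bar z)^{b_{k,\tau}}$ \emph{enclose} $\Pi$ if $b_{1,\tau}<a_{\tau,n}$ and $a_{\tau,1}<b_{2,\tau}$ for all $\tau\in\Phi$.
\end{definition}

In the next two theorems, $\pi_f$ has base change $\Pi$ and $\mu_1,\mu_2$ enclose $\Pi$.

\begin{theorem}\label{endoscopy}
Suppose that $\mu_1$ and $\mu_2$ restrict to $\eta_{E/F}^{n+1}$ on $\A^\times$. Suppose also that, at some finite non-split place $v_0$, they are distinct and neither is a summand of the parameter of $\Pi$. Prescribe signatures $(p'_\tau,q'_\tau)$ with $p_\tau'\geq p_\tau$, $q'_\tau\geq q_\tau$, $p'_\tau+q'_\tau=n+2$ and $q'_{\tau_0}=0$.

Then there are a hermitian space $V'$ with these signatures, a coefficient system $R'$, a representation $\pi'_f$ of $G_{V'}(\A_f)$ with base change $\Pi\boxplus\mu_1\boxplus\mu_2$, a CM character $\chi$, and an injective morphism of motives
\[
M(\pi_f,R)\otimes\chi\hookrightarrow M(\pi'_f,R').
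\]
\end{theorem}

\begin{theorem}\label{JL}
Suppose that $n$ is even, that $\mu_1$ and $\mu_2$ are trivial on $\A^\times$, and that
\[
L(\tfrac12,\Pi\otimes\mu_1^{-1})\,L(\tfrac12,\Pi\otimes\mu_2^{-1})\neq0 .
\]
Let $\psi^E$ be a non-trivial character of $\A_E/(E+\A)$, and let $\Sigma_k$ be the set of finite non-split places with $\epsilon(\frac12,\Pi_v\otimes\mu_{k,v}^{-1},\psi^E_v)=-1$.

Then there is a hermitian space $V'$ that differs from $V$ exactly at the places belonging to one and only one of $\Sigma_1,\Sigma_2$. Moreover, there are a representation $\pi'_f$ of $G_{V'}(\A_f)$ with base change $\Pi$ and an isomorphism of motives
\[
M(\pi_f,R)\simeq M(\pi'_f,R).
\]
\end{theorem}

We use the following published results. They concern the lift of a representation with parameter $\phi$ from dimension $n$ to dimension $m\in\{n,n+1\}$.

\begin{itemize}
\item[(L)] At a finite place, a non-zero lift $\vartheta$ has parameter $\phi^\vee$ if $m=n$, and $\phi^\vee\mu^{-1}\oplus\mu^n$ if $m=n+1$. The lift is non-zero at split places and for unramified data. Let the place be non-split. If $m=n+1$, the lift is non-zero for at least one of the two hermitian spaces, and for both if $\phi$ does not contain $\mu^{-m}$. If $m=n$ is even, it is non-zero for exactly one of them, and this space is isometric to the source if and only if $\epsilon(\frac12,\phi\mu^n,\psi^E)=1$. See \cite[Theorems 4.1 and 4.4]{GI} and \cite{Mi}.
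\item[(G)] Let the target space be anisotropic. An irreducible cuspidal representation has a non-zero global lift if all its local lifts are non-zero and the partial $L$-function $L^S(s,\phi^\vee\mu^{-m})$ does not vanish at $s=\frac{m-n+1}2$. See \cite{Ya} for $m=n$ and \cite[Theorems 1.2 and 1.3]{GQT} for $m=n+1$. These references use the complete $L$-function; the partial one suffices because local factors have no zeros.
\end{itemize}

\begin{proof}[Proof of Theorems \ref{endoscopy} and \ref{JL}]
Put $m=n+1$ for the first theorem and $m=n$ for the second. A Hecke character trivial on $\A^\times$ has the form $\tilde\nu(x)=\nu(x/\bar x)$ for a character $\nu$ of $U(1)$. We twist $\pi_f$, $\mu_1$ and $\mu_2$ simultaneously so that $\mu_1=\mu^{-m}$. By \eqref{twist}, this changes the motives by CM characters, and by the same one on both sides in Theorem \ref{JL}. Write $\mu_2=\mu^m\tilde\nu$, with $\nu$ of type $c$. The condition that $\mu_1,\mu_2$ enclose $\Pi$ now says exactly that $R=S_\lambda V^*$ with $c_\tau\geq\lambda_{\tau,1}\geq\dots\geq\lambda_{\tau,n}\geq0$.

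We look for spaces $V\le W\le V'$, of dimensions $n$, $m$ and $2m-n$, for which $\sigma_f=\vartheta(\pi_f)$ and $\pi'_f=\vartheta(\sigma_f\nu)\nu$ are non-zero. Two applications of (L) show that $\pi'_f$ then has the parameters of $\Pi\boxplus\mu_1\boxplus\mu_2$, respectively of $\Pi$. We put $R'=S_{\lambda'}V'\otimes\det^{-c}$. Its dual has highest weight $(c,\lambda,0)$, respectively $\lambda$, so the archimedean parameters are also the required ones.

Let $m=n+1$. Choose intermediate signatures for $W$. At each finite place other than $v_0$, choose a local space for which the lift is non-zero, unramified almost everywhere. At $v_0$ both spaces are allowed, because $\Pi_{v_0}$ does not contain $\mu_1$. For one of the two choices the product formula holds, and we obtain $W$. We find $V'$ in the same way, because $\Pi_{v_0}\boxplus\mu_1$ does not contain $\mu_2$. The values required by (G) are
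\[
L^S(1,\Pi^\vee\otimes\mu_1)\qquad\text{and}\qquad L^S(1,\Pi\otimes\mu_2^{-1})\,L^S(1,\mu_1\mu_2^{-1}).
\]
They are non-zero by \cite{JS}.

Let $m=n$. The representation $\Pi\otimes\mu_k^{-1}$ is conjugate self-dual and has non-zero central value, so its global root number is $1$. A split place contributes $1$. A real place contributes a product of $n$ equal signs, because all the $a_{\tau,l}$ lie on one side of $b_{k,\tau}$; this product is $1$. So $\Sigma_1$ and $\Sigma_2$ have even cardinality. Define $W$ by changing $V$ at $\Sigma_1$, and $V'$ by changing $W$ at $\Sigma_2$. The local lifts are non-zero by (L). The values required by (G) are $L^S(\frac12,\Pi^\vee\otimes\mu_1)$ and $L^S(\frac12,\Pi\otimes\mu_2^{-1})$. They are non-zero by hypothesis, since the local factors of a unitary generic representation are finite at $\frac12$.

In both cases, Proposition \ref{local} shows that every archimedean representation contributing to $M(\pi_f,R)$ or to $M(\sigma_f\nu,S_{\lambda'}W^*)$ has a non-zero lift. By (G) and Proposition \ref{injective}, the maps $\Theta_{V,W}$ and $\Theta_{W,V'}$ are injective. Theorem \ref{main} and \eqref{twist} give an injective morphism
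\[
M(\pi_f,R)\otimes\chi\delta_{V'}^{-c}\to M(\pi'_f,R'),
\]
with $\chi$ as in Theorem \ref{main}. This proves Theorem \ref{endoscopy}.

When $m=n$ the twist is trivial, and it remains to compare dimensions. In this case we also have $W\le V$. The lift of $\sigma_f^\vee$ to $V$ is $\pi_f^\vee$, and it is governed by the same $L$-value as the lift of $\pi_f$. Hence $\dim M(\sigma_f^\vee,S_\lambda W^*)\le\dim M(\pi_f^\vee,S_\lambda V)$. Complex conjugation turns this into $\dim M(\sigma_f,S_\lambda W)\le\dim M(\pi_f,R)$, so $\Theta_{V,W}$ is bijective. The same argument applies to $\Theta_{W,V'}$.
\end{proof}

\section{Realizations}

\begin{corollary}
The morphisms of Theorems \ref{endoscopy} and \ref{JL} may be chosen to be defined over a number field and to have coefficients in a number field. They are then given by absolute Hodge cycles. In particular they induce embeddings, respectively isomorphisms, of Hodge structures, of filtered de Rham realizations and of $\ell$-adic Galois representations for all $\ell$, compatibly with the comparison isomorphisms.
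\end{corollary}

\begin{proof}
The Shimura varieties, abelian schemes, Hecke correspondences and CM abelian varieties involved are defined over $\overline\Q$. The projectors that cut out our motives may be taken with algebraic coefficients. Spaces of morphisms commute with extension of coefficients, and injectivity is a Zariski open condition, so there is an injective morphism with algebraic coefficients. By \cite[\S2.5]{An}, motivated classes are unchanged by the extension $\overline\Q\subset\C$, they are defined over number fields, and they are absolute Hodge.
\end{proof}

\subsection{Final remarks}\label{final}

Let us explain what Theorem \ref{JL} requires in the analogue of the situation of \cite{MS}. Let $n$ be even. Let $V'$ have the same signatures as $V$, and differ from it at a non-empty set $\Sigma$ of finite places, necessarily of even cardinality. Suppose that $\pi_v$ is a twist of the Steinberg representation for $v\in\Sigma$.

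The parameter at such a place is a character $\chi_v$ tensored with the $n$-dimensional irreducible representation of $SL_2$. The root number of its twist by $\mu_{k,v}^{-1}$ is $-1$ if $\mu_{k,v}=\chi_v$, and $1$ otherwise. The product of the groups $U(1)(F_v)$ over all non-split places, finite or not, is compact and injects into $U(1)(F)\backslash U(1)(\A)$. So we may prescribe $\mu_1$ and $\mu_2$ at all these places. We take them to enclose $\Pi$, to be trivial at the finite non-split places outside $\Sigma$, and to give opposite signs at each place of $\Sigma$. The two global root numbers are then equal. Exchanging the two choices at one place of $\Sigma$ if necessary, we make both equal to $1$.

Thus there is no obstruction coming from signs, and each $\mu_k$ can still vary in an infinite family, ramified at split places. Theorem \ref{JL} gives the motivic transfer from $V$ to $V'$ as soon as each family contains one non-zero central value. This is expected, but we do not prove it.

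For endoscopic representations no such input is needed. If the local condition of Theorem \ref{endoscopy} holds at two places, its proof allows $V'$ to be changed at both of them without changing $\chi$. The same motive then occurs in the cohomology attached to two non-isometric spaces. Theorem \ref{endoscopy} can also be iterated, which gives transfers from $U(n)\times U(1)^{2k}$ to $U(n+2k)$.

\end{document}
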